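\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Prob}{\mathrm{Prob}}

\begin{document}

\title{A Friedman--Ornstein theorem for free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finite-state Markov chain over a nonabelian free group is isomorphic to a Bernoulli shift if the sum of the squares of its interaction strengths is below a constant depending only on the number of states. Two-state chains are assumed to be symmetric. In particular, the free Ising model over $\mathbb F_r$ is Bernoulli when its edge correlation is at most $c/\sqrt r$. For large $r$ this range extends far into the phase with several Gibbs states, and it is optimal up to the value of $c$.
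\end{abstract}

\section{Introduction}

Friedman and Ornstein \cite{FO} proved that every mixing finite-state Markov chain over $\mathbb Z$ is isomorphic to a Bernoulli shift. Beyond amenable groups it is much harder to recognize Bernoulli shifts. Austin and Burton \cite{AB} gave a mixing criterion for completely positive sofic entropy. They used it to show that a sofic group with an element of infinite order has uncountably many actions with this property, none of them a factor of a Bernoulli shift. A Markov measure with completely positive entropy and no direct Bernoulli factor appears in \cite{ABS}. Over free groups, Bowen showed that all mixing Markov chains are uniformly mixing, although the Ising chain at low temperature does not have completely positive entropy \cite[Section 11.4]{Bow20}. So the Friedman--Ornstein theorem fails for free groups, and mixing does not tell us where it fails. We show that it holds in a range which is optimal up to a constant factor.

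Let $G=\mathbb F_r$ with $2\le r<\infty$, and let $S$ consist of the free generators and their inverses. The Cayley tree has edges $\{v,sv\}$ for $s\in S$, and $G$ acts on $A^G$ by the right shift. Let $\pi$ be a strictly positive probability vector on a finite set $A$. Let $(P_s)_{s\in S}$ be stochastic matrices with $\pi(i)P_s(i,j)=\pi(j)P_{s^{-1}}(j,i)$. These define a tree-indexed Markov chain $(\xi_v)_{v\in G}$, in which $\xi_v$ has law $\pi$ and the transition from $\xi_v$ to $\xi_{sv}$ is $P_s$. Its law $\mu$ is a $G$-process, that is, an invariant measure on $A^G$. Put
\[
\kappa_s(i,j)=\frac{P_s(i,j)}{\pi(j)}-1,\qquad \theta_s=\max_{i,j}|\kappa_s(i,j)|,\qquad \theta^2=\sum_{s\in S}\theta_s^2 .
\]

\begin{theorem}\label{main}
For each $n\ge2$ there is $c_n>0$ with the following property. Let $r\ge2$ and let $\mu$ be a Markov chain over $\mathbb F_r$ with $n$ states and $\theta^2\le c_n$. If $n=2$, assume that $\pi$ is uniform. Then $(A^G,\mu)$ is isomorphic to a Bernoulli shift.
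\end{theorem}

\begin{corollary}\label{cor}
The base entropy of this Bernoulli shift is
\[
f(\mu)=\Ent(\pi)-\tfrac12\sum_{s\in S}\mathrm I(\xi_e;\xi_s).
\]
Two such chains over $\mathbb F_r$ are isomorphic if and only if they have the same value of $f$. For every sofic approximation, $\mu$ has completely positive entropy and its sofic entropy is $f(\mu)$.
\end{corollary}

The main example is the free Ising model, where $A=\{\pm1\}$ and $P_s(i,j)=(1+\vartheta ij)/2$. Theorem \ref{main} applies when $2r\vartheta^2\le c_2$. The Ising specification has more than one Gibbs state as soon as $(2r-1)|\vartheta|>1$ \cite[Chapter 12]{Geo}. In that phase the correlations $\vartheta^{|g|}$ are not summable, and Dobrushin-type conditions fail. In the other direction, the chain is not even a factor of a Bernoulli shift when $(2r-1)\vartheta^2>1$, that is, above the Kesten--Stigum bound (see \cite{Lyo} and Section \ref{sec:main}). Thus Bernoullicity is lost at a correlation of order $r^{-1/2}$, while uniqueness is lost at order $r^{-1}$. The same holds for Potts models.

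The closest earlier result is that of Nam, Sly and Zhang \cite{NSZ}. They proved that the free Ising model on a tree of large degree $d$ is a \emph{factor} of a Bernoulli shift when $\vartheta\le c/\sqrt{d-1}$. Their factor map has Brownian motions as its input. Over a nonamenable group a factor of a Bernoulli shift need not be Bernoulli \cite{Popa}, so no improvement of their constant would by itself give an isomorphism.

Our proof observes the process through finitely many noisy, site-by-site measurements, which we call a \emph{tower of probes}. The observer knows in advance a factor $\C$ of the process and some independent i.i.d.\ \emph{seeds}; together these generate a $\sigma$-algebra $\B$. Roughly, the process has \emph{stable posteriors} if conditional one-site distributions depend on the observations in a Lipschitz and nearly local way, for the $L^2$ norm. The definitions are in Section \ref{sec:def}. Here and below, the entropy of a Bernoulli shift means its base entropy.

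\begin{theorem}\label{criterion}
Let $G$ be a countable group with an element of infinite order, and let $\mu$ be a mixing finite-state $G$-process with stable posteriors over $\C$. Let $\F\supseteq\B$ be generated by a tower of probes. For every $\eta>0$ there are Bernoulli shifts $B$ and $B'$, with $B$ of entropy less than $\eta$, and an isomorphism $\F\times B\cong\B\times B'$ which is the identity on $\B$.
\end{theorem}

\begin{theorem}\label{stable}
If $c_n$ is small enough, then every chain as in Theorem \ref{main} has stable posteriors over a factor $\C$ which is trivial or Bernoulli.
\end{theorem}

To prove Theorem \ref{criterion}, we choose each measurement so that its answer has a prescribed probability, whatever the current posterior. The posterior can then be recovered from the answers, uniformly as the time step shrinks. The map in the other direction, from the process to the answers, has no such stability. We obtain it as a limit of maps with finitely many steps, each of which corrects the previous one using a little independent noise. To deduce Theorem \ref{main}, we take both the noise and the seeds from a direct Bernoulli factor of the chain itself.

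Following the posterior under gradual observation is the idea of stochastic localization \cite{Eld,CE}, and it is also the basis of \cite{NSZ}. Adapting a channel to the posterior is related to posterior matching \cite{SF}. Successive correction is modelled on Ornstein's method \cite{Orn}, and coding along a cyclic subgroup goes back to Stepin \cite{Ste}; see also \cite{Sew}. The proof of Theorem \ref{stable} uses equations of Thouless--Anderson--Palmer type \cite{TAP} and an argument of Evans and Schulman \cite{ES}.

Our constant is not sharp. We do not decide whether the Ising chain is Bernoulli all the way to the Kesten--Stigum bound, and we do not treat asymmetric two-state chains.

\section{Preliminaries}

\subsection{Notation}

A \emph{field} on a measure-preserving $G$-system is a measurable function $f$ with values in a compact subset of a Euclidean space. We put $f_v(x)=f(v\cdot x)$, so that $f=f_e$. We write $\sigma(f)$ for the invariant $\sigma$-algebra generated by $f$, and $\|f\|$ for its $L^2$ norm. A measurable set $V$ is identified with the field $1_V$, and hence with a random subset of $G$. The symbol $\propto$ means equality after normalizing to a probability vector. Logarithms are natural.

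Let $\Y\subseteq\Y'$ be invariant $\sigma$-algebras. A \emph{Bernoulli complement} of $\Y$ in $\Y'$ is an i.i.d.\ process $(\beta_v)$, independent of $\Y$, with $\Y'=\Y\vee\sigma(\beta)$. Its entropy is $\Ent(\beta_e)$. Bernoulli complements in an increasing sequence of extensions combine to give one in the union, and their entropies add.

\subsection{Results from Ornstein theory}

We use three known results.
\begin{enumerate}[label=(O\arabic*)]
\item If $G$ has an element of infinite order, then Bernoulli shifts of equal entropy over $G$ are isomorphic \cite{Orn,Ste}.
\item Over $\mathbb F_r$, every nontrivial Bernoulli shift factors onto every Bernoulli shift \cite{Bow11}.
\item In an ergodic $\mathbb Z$-system, suppose that a finite-valued process $y$ is relatively very weak Bernoulli over an invariant $\sigma$-algebra $\Y$. Then $\Y$ has a Bernoulli complement in $\Y\vee\sigma(y)$, whose entropy is the relative entropy of $y$. This is Thouvenot's relative isomorphism theorem \cite{Tho}; see also \cite{Kie,Aus18}. The factor $\Y$ may have infinite entropy.
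\end{enumerate}

\begin{lemma}\label{product}
Consider a mixing action of a group $G$ with an element $a$ of infinite order. Let $\Y$ be an invariant $\sigma$-algebra, and let $y$ be a finite-valued field such that the $y_v$ are conditionally independent given $\Y$. Then $\Y$ has a Bernoulli complement in $\Y\vee\sigma(y)$ of entropy $\Ent(y_e\,|\,\Y)$.
\end{lemma}

\begin{proof}
The process $(y_{a^k})_{k\in\mathbb Z}$ is conditionally independent given $\Y$, so it is relatively very weak Bernoulli. By (O3) there is a function $\beta$ such that $(\beta_{a^k})_k$ is i.i.d., is independent of $\Y$, has the stated entropy, and generates the same $\sigma$-algebra over $\Y$ as $(y_{a^k})_k$. The same then holds on every coset $\langle a\rangle g$. Distinct cosets are conditionally independent given $\Y$, so $(\beta_v)_{v\in G}$ is the required complement.
\end{proof}

\subsection{An estimate for one noisy bit}

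For $p\in[0,1]$ and $q\in(0,1)$, define a binary channel by
\[
\mathsf k_{p,q}(1|1)=\frac{q}{\max(p,q)},\qquad \mathsf k_{p,q}(0|0)=\frac{1-q}{\max(1-p,1-q)}.
\]
If the input $z$ has mean $p$, then the output $y$ has mean $q$ and $\PP(y\ne z)=|p-q|$. Since the binary entropy of $x$ is at most $2\sqrt x$, we have
\begin{equation}\label{cost}
\Ent(y\,|\,z)\le2\sqrt{|p-q|}.
\end{equation}
We measure the remaining uncertainty about $z$ by the concave function $\Phi(x)=\sqrt{x(1-x)}$. A direct calculation gives
\[
\psi(p,q):=\E\,\Phi\big(\PP(z=1\,|\,y)\big)=
\begin{cases}\sqrt{p(q-p)}&p\le q,\\ \sqrt{(1-p)(p-q)}&p\ge q.\end{cases}
\]
In particular $\psi(p,q)\le\sqrt{|p-q|}$. We use the same formula when $q\in\{0,1\}$.

\begin{lemma}\label{bit}
If $p$ is a $[0,1]$-valued random variable with mean $\bar p$, and $q$ is constant, then
\[
\E\,\psi(p,q)\le\tfrac9{10}\Phi(\bar p)+\sqrt{|q-\bar p|},\qquad
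\E\sqrt{|p-q|}\le2\Phi(\bar p)+\sqrt{|q-\bar p|}.
\]
\end{lemma}

\begin{proof}
Both $\psi(p,q)^2$ and $|p-q|$ are $1$-Lipschitz in $q$, so we may assume $q=\bar p$. The second bound then follows from $\E|p-q|\le2q(1-q)$. For the first, we may assume by symmetry that $q\le1/2$, so that $q\le\Phi(q)$. Let $\alpha=\PP(p\le q)$ and $D=\E(q-p)_+=\E(p-q)_+\le\alpha q$. Applying Cauchy--Schwarz on $\{p\le q\}$ and on its complement gives
\[
\E\,\psi(p,q)\le\sqrt{(\alpha q-D)D}+\sqrt{(1-\alpha)(1-q)D}
\le\Big(\frac\alpha2+\sqrt{\alpha(1-\alpha)}\Big)\Phi(q).
\]
The last bracket is at most $(1+\sqrt5)/4<9/10$.
\end{proof}

\section{Probes and stable posteriors}\label{sec:def}

Fix a mixing $G$-process $(A^G,\mu)$ with coordinate field $\xi$ and one-site law $\pi$. We work on its product $X$ with two infinite sequences of independent fields, each i.i.d.\ and uniform on $[0,1]$. Members of the first sequence are \emph{seeds}, and members of the second are \emph{noises}. Fix a factor $\C\subseteq\sigma(\xi)$ and a set $L\in\C$ of sites which may be observed. Let $\B$ be generated by $\C$ and all the seeds.

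\paragraph{Probes.} Let $\G\supseteq\B$ be invariant. A \emph{probe} over $\G$ is a $\{0,1\}$-valued field $z$ with the following property. Given $\G\vee\sigma(\xi)$, the $z_v$ are independent, and $z_v=\zeta$ with probability $\lambda_v(\zeta|\xi_v)$, where $\lambda$ is a $\G$-measurable field of stochastic matrices. A probe comes with a \emph{support} $V\in\B$ such that $V\subseteq L$ and $\lambda(0|\cdot)=1$ off $V$.

A \emph{tower} is a sequence $z^1,\dots,z^m$ in which $z^k$ is a probe over $\F_{k-1}$, where $\F_k=\B\vee\sigma(z^1,\dots,z^k)$. We say that it generates $\F_m$. Its \emph{weight} is the $\Prob(A)$-valued field
\[
w(i)\propto\pi(i)\prod_{k=1}^m\lambda^k(z^k|i).
\]
We require the probes, their supports and the matrices $\lambda^k$ to involve only finitely many seeds and noises. At any point in a construction, a \emph{fresh} seed or noise is one which has not yet been involved.

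\paragraph{Rules.} A \emph{rule} is an operation on fields of the form
\[
f\longmapsto\big[x\mapsto F\big(x,(f_v(x))_{v\in D}\big)\big],
\]
where $D\subseteq G$ is finite, and $F$ is $\B$-measurable in $x$ and Lipschitz in its second argument, uniformly in $x$. The input $f$ may be a tuple of fields. Rules are Lipschitz for $\|\cdot\|$, and a composition of rules is a rule. For finite-valued inputs the Lipschitz condition is automatic.

An operation is \emph{uniformly local} if it is a limit of rules in $\|\cdot\|$, uniformly over all input fields on $X$. A composition of uniformly local operations is uniformly local.

\begin{definition}\label{def}
The process has \textbf{stable posteriors} over $\C$ if, for some choice of $L$, there are
\begin{itemize}
\item an operation $\HH$ from $\Prob(A)$-valued fields to fields with values in a fixed cube in $\mathbb R^A$, which is Lipschitz for $\|\cdot\|$ and uniformly local, with approximating rules involving no seeds, and
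\item finite sets $D_R\subseteq G$ and numbers $\epsilon_R\to0$,
\end{itemize}
such that the following hold for every tower, where $w$ is its weight and $\F$ is the $\sigma$-algebra it generates.
\begin{enumerate}[label=(S\arabic*)]
\item On $L$ we have $\PP(\xi_e=i\,|\,\F)\propto w(i)\exp\big(\HH(w)(i)\big)$.
\item Almost surely, under the conditional law given $\F$, we have $\mathrm I\big(\xi_e;(\xi_v)_{v\notin D_R}\big)\le\epsilon_R$ for all $R$.
\end{enumerate}
\end{definition}

The \emph{defect} of a probe $z$ over $\G$ is
\[
\E\,\big|\,\PP\big(z_e=1\,\big|\,\G,(z_v)_{v\ne e}\big)-\PP(z_e=1\,|\,\G)\,\big|.
\]
For a seed $\tau$ and an integer $K$, called the \emph{mesh}, the \emph{slices} of $\tau$ are the sets $T_t=\{\lfloor K\tau\rfloor=t\}$ for $0\le t<K$.

\begin{lemma}\label{slice}
Suppose $\mu$ has stable posteriors. There is a function $\omega(K)\to0$ with the following property. If $K$ probes in a tower have supports contained in $T_0,\dots,T_{K-1}$ respectively, then the sum of their defects is at most $\omega(K)$.
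\end{lemma}

\begin{proof}
The integrand for the $t$-th probe $z$ vanishes unless $e\in T_t$. The event that some other site of $D_R$ lies in the same slice as $e$ belongs to $\B$ and has probability at most $|D_R|/K$. Suppose that it does not occur and that $e\in T_t$. Given the earlier probes, $z_e$ is then a noisy function of $\xi_e$, and $(z_v)_{v\ne e}$ is an independently noisy function of $(\xi_v)_{v\notin D_R}$. By (S2) and Pinsker's inequality, the conditional mean of the integrand is at most $\sqrt{\epsilon_R}$. So we may take $\omega(K)=\inf_R\big(|D_R|/K+\sqrt{\epsilon_R}\big)$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

Throughout this section we assume the hypotheses of Theorem \ref{criterion}.

\subsection{Rounds}

Let $\G$ be generated by a tower with weight $w$, and let $z$ be a probe over $\G$ with support $V$ and matrices $\lambda$. Let $q$ be a $\G$-measurable field with values in $[\gamma,1-\gamma]$ on $V$, where $\gamma>0$. We call $q$ the \emph{target} and $\gamma$ its \emph{margin}. Take a fresh seed $\tau$ with slices $T_0,\dots,T_{K-1}$, and a fresh noise.

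A \emph{round} produces a $\{0,1\}$-valued field $y$, equal to zero off $V$, as follows. Put $\G_0=\G$. For $t=0,\dots,K-1$ in turn, let $p^t=\PP(z_e=1\,|\,\G_t)$. At each $v\in V\cap T_t$, obtain $y_v$ by passing $z_v$ through the channel $\mathsf k_{p^t_v,q_v}$, using the noise at $v$. Then put $\G_{t+1}=\G_t\vee\sigma(y1_{T_t})$. At the end put $p^K=\PP(z_e=1\,|\,\G_K)$.

Let $p^*$ be the field equal to $p^t$ on $T_t$, and define
\[
\begin{aligned}
u&=\E\big[1_V\sqrt{|p^*-q|}\big],&\qquad \rho&=\E\big[1_V\sqrt{|p^0-q|}\big],\\
\varphi&=\E\,\Phi(p^0),&\qquad \varphi'&=\E\,\Phi(p^K).
\end{aligned}
\]

\begin{lemma}\label{round}
\begin{enumerate}[label=(\alph*)]
\item The field $y1_{T_t}$ is a probe over $\G_t$ with support $V\cap T_t$, and on that support its conditional mean is $q$. The field $z$ is a probe over every $\G_t$. Also $\PP(y\ne z)=\E[1_V|p^*-q|]$.
\item Let $\Y\supseteq\G\vee\sigma(z)$ be an invariant $\sigma$-algebra not involving the new noise. Then $\Y$ has a Bernoulli complement in $\Y\vee\sigma(y)$ of entropy at most $2u$.
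\item $\E[1_V|p^*-p^0|]$ is at most the defect of $z$ over $\G$.
\item $\varphi'\le u$, \ $\varphi'\le\frac9{10}\varphi+\rho$, \ and \ $u\le2\varphi+\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $z$ is a probe over $\G_t$. Given $\G_t\vee\sigma(\xi)$, the pairs $(z_v,y_v1_{T_t}(v))$ are independent, and the law of each depends on $\xi$ only through $\xi_v$. So $y1_{T_t}$ is a probe, and $z$ is a probe over $\G_{t+1}$. The remaining statements are properties of the channel.

(b) The coordinates of $y1_{T_t}$ are independent given $\Y\vee\G_t$. Apply Lemma \ref{product} for each $t$, and bound the entropies by (\ref{cost}).

(c) On the event $e\in T_t$, the outputs in earlier slices are functions of $\G$, of $(z_v)_{v\ne e}$ and of the new noise. So on this event $p^t$ is the conditional expectation of $\PP(z_e=1\,|\,\G,(z_v)_{v\ne e})$ given $\G_t$. Now use Jensen's inequality.

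(d) On $V\cap T_t$ we have $\E[p^K\,|\,\G_t,y_e]=\PP(z_e=1\,|\,\G_t,y_e)$. By concavity, $\varphi'\le\E[1_V\psi(p^*,q)]\le u$. Since the slices are $\G$-measurable, $\E[p^*\,|\,\G]=p^0$. The other two bounds follow from Lemma \ref{bit}, applied conditionally on $\G$.
\end{proof}

We next follow the posterior through a round. The \emph{state} at its start is the $\Prob(A\times\{0,1\})$-valued field $W^0(i,\zeta)=w(i)\lambda(\zeta|i)$. Define $W^t$ in the same way from $\G_t$. We write $\HH(W)$ for $\HH$ applied to the first marginal of $W$. By (S1), on $V$ we have
\begin{equation}\label{post}
p^t=\mathsf p\big(W^t,\HH(W^t)\big),\qquad\text{where}\quad
\mathsf p(W,H)=\frac{\sum_iW(i,1)e^{H(i)}}{\sum_{i,\zeta}W(i,\zeta)e^{H(i)}}.
\end{equation}
Define a probability vector $\mathsf U(W,H,q,y)$ by
\[
\mathsf U(W,H,q,y)(i,\zeta)\propto W(i,\zeta)\,\mathsf k_{\mathsf p(W,H),q}(y|\zeta).
\]
The normalizing sum is at least $\gamma e^{-2\max|H|}$, so $\mathsf U$ is Lipschitz, with a constant depending on $\gamma$. By Bayes' formula,
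\begin{equation}\label{rec}
W^{t+1}=\begin{cases}\mathsf U\big(W^0,\HH(W^t),q,y\big)&\text{on }V\cap T_t,\\ W^t&\text{elsewhere.}\end{cases}
\end{equation}

The next lemma is the reason for prescribing the mean of $y$ in this way. Its rule does not depend on the mesh.

\begin{lemma}\label{decode}
Fix $V$, $\tau$, $\gamma$ and $\epsilon>0$. There are an integer $K_0$ and a rule $F$, involving only $\tau$ and the seeds in $V$, such that
\[
\|W^K-F(W^0,q,y)\|<\epsilon
\]
for every round with this support, seed and margin whose mesh $K$ is a multiple of $K_0$.
\end{lemma}

\begin{proof}
Write $K=K_0K_1$. Define $\widetilde W^0=W^0,\widetilde W^1,\dots,\widetilde W^{K_0}$ by the recursion (\ref{rec}), using the $K_0$ coarse slices of $\tau$ and the same field $y$. Then $\widetilde W^{K_0}$ is a uniformly local function of $(W^0,q,y)$, and this function does not depend on $K$. It suffices to show that $\widetilde W^{K_0}$ is close to $W^K$.

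Let $e_j=\|W^{jK_1}-\widetilde W^j\|^2$, and let $jK_1\le t<(j+1)K_1$. The fields $W^t$ and $W^{jK_1}$ differ on a set of measure at most $1/K_0$. Hence
\[
\|\HH(W^t)-\HH(\widetilde W^j)\|^2\le C(e_j+1/K_0).
\]
Here and below, $C$ depends only on $\gamma$, $A$ and $\HH$.

Because $\tau$ is fresh, induction using (\ref{post}) and (\ref{rec}) shows that $\HH(W^t)$ and $\HH(\widetilde W^j)$ depend on $\tau$ only through the field $\min(\lfloor K\tau\rfloor,t)$. Given that field and everything other than $\tau$, the probability that $e\in T_t$ is at most $1/(K-t)$. Therefore
\[
\E\big[1_{T_t}|W^{t+1}-\widetilde W^{j+1}|^2\big]\le\frac{C}{K-t}\,(e_j+1/K_0).
\]
Fix $\alpha>0$. Each site is updated only once, so summing over $t$ gives
\[
e_{j+1}\le e_j+\frac{C}{\alpha K_0}(e_j+1/K_0)\qquad\text{whenever }j+1\le(1-\alpha)K_0 .
\]
Since $e_0=0$, we get $e_j\le\exp(C/\alpha)/K_0$ for $j\le(1-\alpha)K_0$. The sites updated later have measure at most $\alpha+1/K_0$. So
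\[
e_{K_0}\le\exp(C/\alpha)/K_0+C(\alpha+1/K_0).
\]
Choose $\alpha$ small and then $K_0$ large.
\end{proof}

\subsection{Networks}

A \emph{network} $\N$ is a finite or infinite list of \emph{layers} $\ell=1,2,\dots$. Layer $\ell$ has a support $V^\ell\in\B$ and a rule $Q^\ell$, whose inputs are $\{0,1\}$-valued fields $y^1,\dots,y^{\ell-1}$. The rule vanishes off $V^\ell$, and on $V^\ell$ it takes values in $[\gamma_\ell,1-\gamma_\ell]$ for some $\gamma_\ell>0$. We say that $y=(y^\ell)_\ell$ has the \emph{law of $\N$} if, for each $\ell$, the bits $y^\ell_v$ are conditionally independent with means $Q^\ell(y)_v$, given $\B$ and the lower layers.

A \emph{realization} of a finite network is a tower in which some of the probes are assigned to layers. The supports of the probes assigned to layer $\ell$ must partition $V^\ell$, and we let $y^\ell$ be the sum of these probes. Thus each bit $y^\ell_v$ with $v\in V^\ell$ belongs to one probe, and the other bits are zero. If $z^k$ is assigned to $\ell$ and has support $V_k$, we require the following.
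\begin{enumerate}[label=(R\arabic*)]
\item At sites of $V_k$, the rule $Q^\ell$ reads no bit belonging to any of $z^k,z^{k+1},\dots$.
\item On $V_k$ we have $\PP(z^k_e=1\,|\,\F_{k-1})=Q^\ell(y)$.
\end{enumerate}
The realization is \emph{$\delta$-fine} if two further conditions hold. First, the defects of the assigned probes sum to less than $\delta$. Second, any two given distinct bits belong to the same probe with probability less than $\delta$. Nothing is required of the unassigned probes.

\begin{lemma}\label{law}
Let $\N_1,\N_2,\dots$ be finite networks, each extending the previous one, with union $\N$. Let $y(N)$ be the layers of a $\delta_N$-fine realization of $\N_N$, where $\delta_N\to0$. If $y^\ell(N)\to y^\ell$ in probability for each $\ell$, then $y$ has the law of $\N$.
\end{lemma}

\begin{proof}
Let $D$ be a nonempty finite set of pairs $(\ell,v)$, and let $\phi$ be $\B$-measurable with $|\phi|\le1$. Consider the moment
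\[
\E\Big[\phi\prod_{(\ell,v)\in D}\big(y^\ell_v-Q^\ell(y)_v\big)\Big].
\]
Evaluate it first in a $\delta$-fine realization. The product vanishes unless every bit in $D$ belongs to a probe. Which probes they belong to is $\B$-measurable, and these probes are distinct outside an event of probability at most $|D|^2\delta$. When they are distinct, (R1) and (R2) show that the factor from the latest probe has conditional mean zero, given a $\sigma$-algebra for which the other factors are measurable. So the moment has absolute value at most $|D|^2\delta$. It therefore vanishes for the limit $y$. It also vanishes under the law of $\N$.

These moments determine the joint law with $\B$. Indeed, take a finite set of bits which is closed under reading by the rules. By induction on its size, removing a bit of highest layer, every function of these bits is a linear combination of $1$ and the above products, with bounded $\B$-measurable coefficients.
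\end{proof}

\subsection{Refining a realization}

The order of quantifiers in the next statement is essential: $\N'$ and $\Gamma$ are chosen before $\delta'$.

\begin{proposition}\label{refine}
For every finite network $\N$ and every $\eta>0$ there is $\delta>0$ with the following property. Take a $\delta$-fine realization of $\N$, with layers $y$, which generates $\F$. Let $f$ be a finite-valued $\F$-measurable field and let $\epsilon>0$. Then there are a finite network $\N'$ extending $\N$ and a rule $\Gamma$ such that, for every $\delta'>0$, some $\delta'$-fine realization of $\N'$, with layers $y'$, generates a $\sigma$-algebra $\F'\supseteq\F$ and satisfies:
\begin{enumerate}[label=(\roman*)]
\item $\PP(y'^\ell\ne y^\ell)<\eta$ for every layer $\ell$ of $\N$;
\item $\F$ has a Bernoulli complement in $\F'$ of entropy less than $\eta$;
\item $\PP(\Gamma(y')\ne f)<\epsilon$.
\end{enumerate}
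\end{proposition}

\begin{proof}
\emph{Step 1: slicing the unassigned probes.} Let $m_0$ be the number of unassigned probes. Choose $K'$ with $m_0\sqrt{\omega(K')}<\eta/200$. Using a fresh seed, replace each unassigned probe $z$ by the $K'$ consecutive probes $z1_{T_0},\dots,z1_{T_{K'-1}}$. This changes neither $\F$ nor anything about the assigned probes. Write the resulting tower as $z^1,\dots,z^m$, with supports $V_k$ and $\sigma$-algebras $\F_k$. Let $W^{(k)}$ be the state associated with $z^k$ over $\F_{k-1}$.

\emph{Step 2: the shape of the new tower.} For $k=1,\dots,m$ in turn, we perform rounds $(k,0),\dots,(k,J_k)$ on $z^k$, and then observe $z^k$ itself as an unassigned probe. Each round has its own fresh seed and noise, and all have the same mesh $K$. By Lemma \ref{round}(a) the result is a tower, and it generates some $\F'\supseteq\F$.

The outputs produced before round $(k,0)$ are functions of $\F_{k-1}$ and fresh noise. So they do not change the conditional law of $(\xi,z^k)$ given $\F_{k-1}$, or the defect of $z^k$. Once $z^i$ has been observed, the likelihoods of the rounds performed on it no longer depend on the spins, so they cancel from the weight. Thus the state at the start of round $(k,0)$ is $W^{(k)}$, however the earlier rounds were designed.

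Let $q^{k,j}$ and $y^{k,j}$ be the target and output of round $(k,j)$. Let $p^{k,j}$ be the conditional mean of $z^k$ at its start, and let $p^{k,J_k+1}$ be the conditional mean after the last round.

If $z^k$ is assigned to layer $\ell$, we assign the probes of round $(k,0)$ to layer $\ell$ and put $q^{k,0}=Q^\ell(y')$ on $V_k$. By (R1), this uses only outputs of earlier rounds. Every other round will be a new layer, with support $V_k$. We list the new layers in lexicographic order after those of $\N$. It remains to choose the numbers $J_k$ and the rules for the new layers.

\emph{Step 3: choosing the rules.} We will also construct rules $\hat z^k$ in the layers $y'$ such that
\begin{equation}\label{guess}
\PP(\hat z^k\ne z^k)\le6\epsilon_k .
\end{equation}
The numbers $\epsilon_k\in(0,1)$ are chosen in the order $k=m,m-1,\dots,1$, subject to finitely many upper bounds. To begin, approximate $f$ by a rule $\Gamma_0(z^1,\dots,z^m)$ with probability of error less than $\epsilon/2$. Require the $\epsilon_k$ to be so small that (\ref{guess}) implies (iii) for $\Gamma=\Gamma_0(\hat z^1,\dots,\hat z^m)$. Require also that $\epsilon_k<\eta/(400m)$.

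Suppose $\epsilon_k$ has been fixed. Choose $J_k\ge1$ with $(9/10)^{J_k}<\epsilon_k$. Choose $\gamma>0$ with $(J_k+1)\sqrt{3\gamma}<\epsilon_k$, and no larger than any margin in $\N$. Apply Lemma \ref{decode} repeatedly, and then (\ref{post}). This gives rules $F_{k,j}$ for $0\le j\le J_k+1$ such that
\begin{equation}\label{Fkj}
\Big\|1_{V_k}\Big(p^{k,j}-F_{k,j}\big(W^{(k)},(q^{k,i},y^{k,i})_{i<j}\big)\Big)\Big\|<\gamma .
\end{equation}
This holds for \emph{all} choices of targets with margin $\gamma$, provided that $K$ is sufficiently divisible.

The field $W^{(k)}$ is $\F_{k-1}$-measurable, so it can be approximated arbitrarily well by a rule $\widehat W(z^1,\dots,z^{k-1})$ which involves no new seeds. Choose such a rule, and impose upper bounds on $\epsilon_1,\dots,\epsilon_{k-1}$, with the following effect: if (\ref{guess}) holds for the indices below $k$, then replacing $W^{(k)}$ by $\widehat W(\hat z^1,\dots,\hat z^{k-1})$ changes each $F_{k,j}$ by less than $\gamma$ in norm. Call the fields resulting from this replacement $\hat p^{k,j}$. This completes the choices at index $k$.

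Now define the targets and guesses in increasing order of $(k,j)$. For a new layer $(k,j)$, let $q^{k,j}$ be the point of $[\gamma,1-\gamma]$ nearest to $\hat p^{k,j}$ on $V_k$, where $\gamma$ is the number chosen for $k$. Let $\hat z^k$ be the indicator of $V_k\cap\{\hat p^{k,J_k+1}>1/2\}$. By induction, these are rules in the outputs of earlier rounds, and they do not depend on $K$. They involve only the old seeds and those of earlier rounds, so the seed of each round is indeed fresh. This defines $\N'$ and $\Gamma$. Conditions (R1) and (R2) hold in the new tower.

\emph{Step 4: the guesses.} Write $u_{k,j}$, $\rho_{k,j}$ and $\varphi_{k,j}$ for the quantities attached to round $(k,j)$, and put $\varphi_{k,J_k+1}=\E\,\Phi(p^{k,J_k+1})$. Assume (\ref{guess}) for the indices below $k$. By (\ref{Fkj}), we have $\|1_{V_k}(p^{k,j}-\hat p^{k,j})\|<2\gamma$. Hence $\rho_{k,j}\le\sqrt{3\gamma}$ for each new layer, and these values of $\rho_{k,j}$ sum over $j$ to less than $\epsilon_k$. Lemma \ref{round}(d) now gives
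\begin{equation}\label{sums}
\varphi_{k,J_k+1}\le2\epsilon_k,\qquad
\sum_{j=1}^{J_k}\varphi_{k,j}\le10(u_{k,0}+\epsilon_k),\qquad
\sum_{j=0}^{J_k}u_{k,j}\le21(u_{k,0}+\epsilon_k).
\end{equation}
Since $\E|z^k-p^{k,J_k+1}|\le\varphi_{k,J_k+1}$, we obtain
\[
\PP(\hat z^k\ne z^k)\le2\,\E\big[1_{V_k}|z^k-\hat p^{k,J_k+1}|\big]\le4\epsilon_k+4\gamma\le6\epsilon_k .
\]
This proves (\ref{guess}) by induction, and hence (iii).

\emph{Step 5: the old layers and the noise.} For a layer $\ell$ of $\N$, let $\Delta_\ell=\PP(y'^\ell\ne y^\ell)$. Let $p^{k,*}$ denote the field $p^*$ of round $(k,0)$. If $z^k$ is assigned to $\ell$, then $p^{k,0}=Q^\ell(y)$ on $V_k$ by (R2). Sum over these $k$ and use Lemma \ref{round}(a) and (c):
\[
\Delta_\ell=\sum_k\E\big[1_{V_k}|p^{k,*}-Q^\ell(y')|\big]
\le\delta+\E|Q^\ell(y)-Q^\ell(y')|
\le\delta+C\sum_{\ell'<\ell}\Delta_{\ell'} .
\]
Here $C$ depends only on $\N$. So if $\delta$ is small enough in terms of $\N$ and $\eta$, then (i) holds and $\sum_\ell\sqrt{\Delta_\ell}<\eta/200$.

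The probes assigned to layer $\ell$ have disjoint supports. By Jensen's inequality, their values of $u_{k,0}$ sum to at most $\sqrt{\Delta_\ell}$. For an unassigned probe we have
\[
u_{k,0}\le\E\Big[1_{V_k}\sqrt{|p^{k,*}-p^{k,0}|}\Big]+\epsilon_k .
\]
By Lemmas \ref{round}(c) and \ref{slice}, the first terms on the right sum to at most $\sqrt{\omega(K')}$ over the slices of any one original probe. Apply Lemma \ref{round}(b) to each round in turn and use (\ref{sums}). We find that $\F$ has a Bernoulli complement in $\F'$ of entropy at most
\[
42\Big(\sum_\ell\sqrt{\Delta_\ell}+m_0\sqrt{\omega(K')}+2\sum_k\epsilon_k\Big)<\eta .
\]
This proves (ii).

\emph{Step 6: fineness.} The number $M$ of rounds does not depend on $K$. By Lemma \ref{slice}, the assigned probes of the new tower have total defect at most $M\omega(K)$. Two given distinct bits belong to the same probe with probability at most $M/K$. So the new realization is $\delta'$-fine when $K$ is large and sufficiently divisible.
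\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{criterion}]
We may assume $\eta<1$. Let $\N_0$ be the empty network, and let $\R_0$ be the given tower, with no probe assigned.

Suppose that $\N_N$ and rules $\Gamma_1,\dots,\Gamma_N$ have been chosen. Take $\eta_N<2^{-N-1}\eta$ so small that changing each layer with probability less than $\eta_N$ changes the value of each of these rules with probability less than $2^{-N}$. Let $\delta_N\le2^{-N}$ be given by Proposition \ref{refine} for $\N_N$ and $\eta_N$. Only now, if $N\ge1$, choose the realization $\R_N$ of $\N_N$: take a $\delta_N$-fine one supplied by the previous application of the proposition. Let $f_N$ be the tuple of all probes in $\R_0,\dots,\R_N$. Apply the proposition to $\R_N$, with $f=f_N$ and $\epsilon=2^{-N}$, to obtain $\N_{N+1}$ and $\Gamma_{N+1}$.

Let $\F_\infty$ be generated by all these towers. By (ii), $\F$ has a Bernoulli complement $B$ in $\F_\infty$ of entropy less than $\eta$.

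By (i), each layer converges in probability to an $\F_\infty$-measurable field $y^\ell$. By (iii) and the choice of the $\eta_N$,
\[
\PP\big(\Gamma_{N+1}(y)\ne f_N\big)\le2^{-N+1}.
\]
So every probe is measurable with respect to $\B\vee\sigma(y^1,y^2,\dots)$, and this $\sigma$-algebra equals $\F_\infty$. By Lemma \ref{law}, $y$ has the law of the union of the networks. Applying Lemma \ref{product} to one layer after another, we see that $\B$ has a Bernoulli complement $B'$ in $\F_\infty$. Thus $\F\times B\cong\F_\infty\cong\B\times B'$ over $\B$.
\end{proof}

\section{Proof of Theorem \ref{stable}}\label{sec:stable}

Now let $G=\mathbb F_r$ and let $\mu$ be as in Theorem \ref{main}. Constants denoted by $C$ depend only on $n$, and we take $\theta$ as small as needed in terms of $n$. The space $X$ is the one from Section \ref{sec:def}.

\begin{lemma}\label{tempered}
The representation of $G$ on the mean-zero functions in $L^2(X)$ embeds in a multiple of the regular representation. Consequently, for $f$ of mean zero and real numbers $b_s$,
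\begin{equation}\label{haag}
\Big\|\sum_{s\in S}b_sf_s\Big\|\le2\Big(\sum_{s\in S}b_s^2\Big)^{1/2}\|f\|.
\end{equation}
Moreover, the operation $f\mapsto\E f$ is uniformly local.
\end{lemma}

\begin{proof}
The operator $P_s$ has norm at most $\theta_s$ on the mean-zero functions in $L^2(\pi)$. Let $f$ have mean zero and depend only on the coordinates in a ball of radius $R$. By the Markov property, $|\langle f_g,f\rangle|$ is at most $\|f\|^2$ times the product of the $\theta_s$ over the letters of the reduced word $g$, omitting $R$ letters at each end. Since $\theta<1$, this is square-summable over $G$. In particular the action is mixing.

A square-summable positive definite function is a coefficient of the regular representation \cite[13.8.6]{Dix}, and the functions $f$ just considered are dense. This proves the first assertion. Inequality (\ref{haag}) is Haagerup's inequality for words of length one \cite{Haa}. Finally, since $G$ is nonamenable, averaging over $S$ has norm less than $1$ on mean-zero functions. Its powers are rules which converge uniformly to $f\mapsto\E f$.
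\end{proof}

\subsection{The factor $\C$}

If $n\ge3$, let $\C$ be trivial and let $L$ be everything. In this case a \emph{block} is a single vertex.

If $n=2$, write $A=\{\pm1\}$. The products of spins along edges are independent of each other and of $\xi_e$. Fix a generator $a$ and put $\varepsilon_v=\xi_v\xi_{av}$. Along each coset of $\langle a\rangle$, run a counter $\chi_v\in\{0,1,2\}$ by the recursion
\[
\chi_{av}=\begin{cases}\chi_v-1&\text{if }\chi_v>0,\\ 1&\text{if }\chi_v=0\text{ and }\varepsilon_v=+1,\\ 2&\text{if }\chi_v=0\text{ and }\varepsilon_v=-1.\end{cases}
\]
The input $+1,-1,+1$ sends every value of the counter to $1$. So almost surely the recursion has a unique solution, and $\chi_v$ is a function of the earlier values of $\varepsilon$ on its coset. Let $\C=\sigma(\chi)$. On distinct cosets, $\chi$ consists of independent copies of a mixing Markov chain over $\mathbb Z$. Hence $\C$ is Bernoulli, by \cite{FO} applied on each coset.

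Call the edge $\{v,av\}$ \emph{matched} if $\chi_v=0$. These edges form a matching, and a vertex is unmatched with positive probability. If $v$ is matched, write $v^*$ for its partner and $\varsigma_v=\xi_v\xi_{v^*}$. This sign is $\C$-measurable. A block is now a matched pair or an unmatched vertex. Let $L$ contain the unmatched vertices and the vertices with $\chi_v=0$, so that it meets each block once.

Given $\C$, the products along unmatched edges and the spin $\xi_e$ still have their original independent laws. To see this, replace $\varepsilon_v$ by an independent copy wherever $\chi_v\ne0$. Since $\chi_v$ depends only on earlier values, the new sequence has the same law as the old one. By uniqueness, it also has the same counter.

\subsection{The form of the posterior}

We recall the description of Markov chains on a tree by boundary laws \cite[Chapter 12]{Geo}, applied to the tree of blocks. Terms involving $v^*$ are to be omitted when $v$ is unmatched.

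Fix weights $w_v\in\Prob(A)$ for $v\in L$. A \emph{boundary law} consists of vectors $M_v\in\Prob(A)$ and functions $t_{sv\to v}:A\to[1-\theta_s,1+\theta_s]$, one for each directed unmatched edge, with the following properties. Put
\[
h_v=\sum_{s:\,sv\ne v^*}\log t_{sv\to v},\qquad H_v(i)=h_v(i)+h_{v^*}(\varsigma_vi).
\]
We require that
\begin{equation}\label{vertex}
M_v\propto w_ve^{H_v}\quad\text{and}\quad M_{v^*}(i)=M_v(\varsigma_vi)\qquad\text{for }v\in L,
\end{equation}
and that
\begin{equation}\label{edge}
t_{sv\to v}=1+\kappa_s\,\mathsf n(M_{sv},t_{v\to sv}).
\end{equation}
Here $\mathsf n(M,t)$ is the probability vector proportional to $M/t$, and $\kappa_s$ acts as a matrix.

A boundary law defines a Markov chain on the tree of blocks, with one-site marginals $M_v$. On a finite subtree, its law is proportional to the product of the weights, the factors $1+\kappa_s$ on the internal unmatched edges, and the functions $t$ on the edges entering the subtree.

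\begin{lemma}\label{boundary}
Let a tower generate $\F$ and have weight $w$. Almost surely, the conditional law of $\xi$ given $\F$ comes from a boundary law for the weights $(w_v)$.
\end{lemma}

\begin{proof}
For the empty tower take $t\equiv1$ and $w=M=\pi$, noting that $\kappa_s\pi=0$. Now add one probe. Conditioning on its values at finitely many sites multiplies the weights there by the likelihoods. The result again comes from a boundary law: keep $t$ on each directed edge with no observed site behind it, and recompute the others recursively. Let the set of observed sites increase to $G$. The conditional laws converge by the martingale theorem, each weight is eventually constant, and the functions $t$ converge along a subsequence. The equations and the formulas on finite subtrees pass to the limit.
\end{proof}

\subsection{Proof of (S1)}

For $t$ with values in $[1-\theta_s,1+\theta_s]$, the map $\mathsf n$ is $C$-Lipschitz, and $M\mapsto\mathsf n(M,t)-M$ is $C\theta_s$-Lipschitz. Given $M,M'\in\Prob(A)$, consider the two equations (\ref{edge}) belonging to one edge:
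\[
t=1+\kappa_s\mathsf n(M,t'),\qquad t'=1+\kappa_{s^{-1}}\mathsf n(M',t).
\]
They define a contraction in $(t,t')$. So they have a unique solution, which is $C\theta_s$-Lipschitz in $(M,M')$. It follows that
\[
\log t=\kappa_sM+\Psi_s(M,M'),
\]
where
\[
\Psi_s=\big(\log t-(t-1)\big)+\kappa_s\big(\mathsf n(M,t')-M\big)
\]
is $C\theta_s^2$-Lipschitz.

For any $\Prob(A)$-valued field $M$ on $X$, define
\[
h(M)_v=\sum_{s\in S}\kappa_s(M_{sv}-\E M)-\sum_{s:\,sv=v^*}\kappa_sM_{sv}+\sum_{s:\,sv\ne v^*}\Psi_s(M_{sv},M_v),
\]
and put $H(M)_v(i)=h(M)_v(i)+h(M)_{v^*}(\varsigma_vi)$. Subtracting $\E M$ allows us to apply (\ref{haag}) to each matrix entry of the first sum. The second sum has at most one term, and passing to the partner of a vertex preserves the measure. Therefore
\[
\|H(M)-H(M')\|\le C(\theta+\theta^2)\|M-M'\| .
\]
The operation $H$ takes values in a fixed cube, and it is uniformly local by Lemma \ref{tempered}.

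For a field $w$, let $\Theta_w(M)$ be the field defined by (\ref{vertex}) with $H(M)$ in place of $H$. The probability vector proportional to $we^H$ is $C$-Lipschitz in $H$, uniformly in $w$. So for small $\theta$, the map $\Theta_w$ contracts $\|\cdot\|$ by a factor of at most $1/2$. It is also Lipschitz in $w$, because $H$ is bounded. Its unique fixed point $M(w)$ is therefore Lipschitz in $w$. It is also uniformly local, since the iterates converge at a uniform rate. Put $\HH(w)=H(M(w))$. No seeds are involved in this operation.

Now take a tower with weight $w$, and let $M(i)=\PP(\xi_e=i\,|\,\F)$. This is a field on $X$ with $\E M=\pi$, so $\kappa_s\E M=0$. By Lemma \ref{boundary} and the uniqueness of the solution on each edge, $M=\Theta_w(M)$. Hence $M=M(w)$, which proves (S1).

\subsection{Proof of (S2)}

Consider the chain defined by any boundary law, and root the tree of blocks at the block containing $e$. Suppose that a block is joined to its parent by an edge with label $s$. Let $\mathsf K$ be the transition matrix from the spin of the child to the spin of the parent. Its rows are proportional to one fixed vector, multiplied entrywise by factors in $[1-\theta_s,1+\theta_s]$. So any two rows agree entrywise up to factors $1\pm C\theta_s$. For input laws $\nu$ and $\nu'$, Pinsker's inequality gives
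\[
\mathrm D(\nu\mathsf K\,\|\,\nu'\mathsf K)\le\chi^2(\nu\mathsf K\,\|\,\nu'\mathsf K)
\le C\theta_s^2\|\nu-\nu'\|_1^2\le2C\theta_s^2\,\mathrm D(\nu\,\|\,\nu').
\]
Thus, for any function $Y$ of the spins in the child's subtree,
\[
\mathrm I(\text{parent};Y)\le2C\theta_s^2\,\mathrm I(\text{child};Y).
\]
The subtrees of the children are conditionally independent given the parent, so mutual information with the parent is subadditive over them. A block has at most two edges with each label, so the coefficients sum to at most $4C\theta^2\le1/2$. By induction, the mutual information between $\xi_e$ and the spins in all blocks at distance at least $R$ is at most $2^{-R}\log n$. These blocks contain every vertex outside the ball of radius $2R+1$. Together with Lemma \ref{boundary}, this proves (S2) and completes the proof of Theorem \ref{stable}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

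\begin{proof}[Proof of Theorem \ref{main}]
We first set aside a direct Bernoulli factor. A nontrivial factor of a mixing action of $\mathbb F_r$ is free. So in such a factor, every set of positive measure contains a set of positive measure which has no two adjacent sites.

If $n\ge3$, write $A=\{1,\dots,n\}$, and begin a tower with the probes $1_{\{\xi=i\}}$ for $i=3,\dots,n$. In the factor which they generate, choose a set $E\subseteq\{\xi\in\{1,2\}\}$ of positive measure with no two adjacent sites. Add the probe $1_{\{\xi=1\}\setminus E}$.

If $n=2$, choose a set $E\in\C$ of positive measure which consists of unmatched vertices, no two of them adjacent. Take the single probe $1_{\{\xi=1\}\cap(L\setminus E)}$.

In either case give the probes support $L$, and let $X'$ be the factor of $(A^G,\mu)$ generated by $\C$ and these probes. It determines all spins off $E$. By Lemma \ref{boundary}, the spins on $E$ are conditionally independent given $X'$, and each takes two values with positive probability. Lemma \ref{product} gives
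\[
(A^G,\mu)\cong X'\times B_0,
\]
where $B_0$ is a Bernoulli shift of entropy $\eta>0$.

Let $\Omega$ be the Bernoulli shift formed by all the seeds. Our tower generates $X'\times\Omega$, and $\B=\C\times\Omega$. By Theorems \ref{criterion} and \ref{stable}, there are Bernoulli shifts $B$ and $B'$, with $B$ of entropy less than $\eta$, and an isomorphism
\[
X'\times B\times\Omega\cong\C\times B'\times\Omega
\]
which is the identity on $\Omega$. Equivalently, we have an equivariant measurable family of measure space isomorphisms $\Xi_\omega:X'\times B\to\C\times B'$, indexed by $\omega\in\Omega$.

By (O1), we have $B_0\cong B\times B_1$ for some nontrivial Bernoulli shift $B_1$. By (O2), there is a factor map $\phi:B_1\to\Omega$. The map
\[
(x,b,b_1)\longmapsto\big(\Xi_{\phi(b_1)}(x,b),\,b_1\big)
\]
is then an isomorphism of $G$-systems. Hence
\[
(A^G,\mu)\cong X'\times B\times B_1\cong\C\times B'\times B_1,
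\]
and the right-hand side is a Bernoulli shift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For any sofic approximation, the sofic entropy of a Bernoulli shift is its base entropy, whether finite or infinite \cite{Bow10b,KL}. Since $\mu$ has a finite generator, the base entropy is finite. It therefore equals the $f$-invariant \cite{Bow10a}, which for a Markov chain is given by the stated formula \cite{Bow10c}. The classification follows from the invariance of $f$ and from (O1). Bernoulli shifts have completely positive sofic entropy by \cite{Kerr}.
\end{proof}

Finally, we recall why the constant $c_n$ cannot be replaced by a quantity which grows with $r$. Take $\pi$ uniform and $P_s(i,j)=(1-\vartheta)/n+\vartheta 1_{\{i=j\}}$ with $0<\vartheta<1$, so that $\theta^2=2r(n-1)^2\vartheta^2$. A normalized mean-zero function of $\xi_e$ has correlation $\vartheta^{|g|}$ with its translate by $g$. If the chain is a factor of a Bernoulli shift, then Haagerup's inequality on the sphere of radius $k$ gives $\vartheta^k\le(k+1)(2r-1)^{-k/2}$ for every $k$. Thus $(2r-1)\vartheta^2\le1$, and $\theta^2$ is bounded in terms of $n$ alone.

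\end{document}
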